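\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{On bendings of convex surfaces near the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $1/3$ is the critical H\"older exponent for bending a smooth closed surface of positive Gauss curvature in $\R^3$. If $\alpha>1/3$, every Lipschitz curve in $C^{1,\alpha}$ of isometric immersions that starts at such a surface moves it rigidly. If $\alpha<1/3$, there is a continuously differentiable curve that does not. The total mean curvature takes the role that the kinetic energy has in Onsager's conjecture.
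\end{abstract}
\maketitle

\section{Introduction}
Let $(\Sigma,g)$ be a closed, connected, oriented surface with a smooth Riemannian metric. A map $u\in C^1(\Sigma;\R^3)$ is \emph{isometric} if $du\cdot du=g$. A \emph{bending} of an isometric map $u_0$ is a family $\{u_t\}_{t\in[0,1]}$ of isometric maps that starts at $u_0$. It is \emph{trivial} if each $u_t$ is the composition of $u_0$ with a rigid motion, by which we mean an orientation preserving isometry of $\R^3$. An \emph{ovaloid} is a smooth isometric embedding $u_0:\Sigma\to\R^3$ with positive Gauss curvature.

By the theorem of S.~Cohn-Vossen and G.~Herglotz \cite{Herglotz}, an ovaloid is determined by $g$ among isometric maps of class $C^2$, up to an isometry of $\R^3$. J.~Nash \cite{Nash} and N.~Kuiper \cite{Kuiper} have shown that this is false in $C^1$. The question of which H\"older exponent separates the two regimes goes back to Yu.~Borisov and has been raised by M.~Gromov \cite[p.~219]{GromovPDR}, \cite[Question 36]{Gromov} and S.-T.~Yau \cite[Problem 27]{Yau}. The following result is due to Yu.~Borisov \cite{Borisov1}. A short proof has been given by S.~Conti, C.~De Lellis, and L.~Sz\'ekelyhidi \cite{CDS}.

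\begin{theorem}\label{borisov}
Let $u_0$ be an ovaloid and $\alpha>2/3$. Every isometric map in $C^{1,\alpha}(\Sigma;\R^3)$ is congruent to $u_0$.
\end{theorem}

I.~Newell and L.~Nguyen \cite{NewellNguyen} have recently obtained rigidity theorems in the Sobolev space $W^{1+2/3,3}$. In the opposite direction, Yu.~Borisov \cite{Borisov2} has constructed irregular $C^{1,\alpha}$ deformations of analytic convex surfaces for small $\alpha$. The Nash--Kuiper theorem for discs has been extended to $\alpha<1/7$ in \cite{CDS} and to $\alpha<1/5$ by C.~De Lellis, D.~Inauen, and L.~Sz\'ekelyhidi \cite{DIS}. W.~Cao, J.~Hirsch, and D.~Inauen \cite[Theorem 1.1]{CHI} have improved this as follows.

\begin{theorem}\label{CHI theorem}
Let $\alpha<1/3$. Every short immersion into $\R^3$ of a closed disc with a $C^2$ metric is a uniform limit of isometric immersions of class $C^{1,\alpha}$.
\end{theorem}

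The same exponent appears in Onsager's conjecture. Weak solutions of the Euler equations of class $C^\alpha$ conserve energy if $\alpha>1/3$, by work of P.~Constantin, W.~E, and E.~Titi \cite{CET}, and need not do so if $\alpha<1/3$, by work of P.~Isett \cite{Isett}. This has led to the question whether isometric immersions have some form of rigidity as soon as $\alpha>1/3$; see \cite[\S1]{CHI} and, for the analogy between the two problems, \cite[\S6.3]{DS}. C.~De Lellis and D.~Inauen \cite{DI} have found a transition at $\alpha=1/2$ that concerns the Levi-Civita connection. We are not aware of an earlier rigidity theorem that reaches down to $1/3$.

In this paper, we answer this question and determine the critical exponent for bendings.

\begin{theorem}\label{rigid}
Let $u_0$ be an ovaloid and $\alpha>1/3$. Let $\{u_t\}_{t\in[0,1]}$ be a bending of $u_0$ such that $t\mapsto u_t\in C^{1,\alpha}(\Sigma;\R^3)$ is Lipschitz continuous or, more generally, H\"older continuous with an exponent greater than $1/3$. Then the bending is trivial.
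\end{theorem}

\begin{theorem}\label{flexible}
Let $u_0$ be an ovaloid and $\alpha\in(0,1/3)$. There is a bending $\{u_t\}_{t\in[0,1]}$ of $u_0$ with the following properties.
\begin{itemize}
\item[$\circ$] $t\mapsto u_t\in C^{1,\alpha}(\Sigma;\R^3)$ is continuously differentiable.
\item[$\circ$] For every $t>0$, $u_t$ is an embedding that is not of class $C^{1,1/3}$. In particular, $u_t$ is not congruent to $u_0$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{rigid} is new for the round sphere. It does not say that an individual isometric map of class $C^{1,\alpha}$ with $\alpha\in(1/3,2/3]$ is congruent to $u_0$. That question, the case of bendings that are merely continuous in $t$, and the endpoint $\alpha=1/3$ are not settled here.
\end{remark}

Theorem \ref{rigid} comes from a conservation law. Given a smooth immersion $v:\Sigma\to\R^3$, let $\cH(v)$ be the integral of its mean curvature. It is known that $\cH$ is constant along smooth bendings; see the work of F.~Almgren and I.~Rivin \cite{AlmgrenRivin}. We show that this persists in the Onsager range. No convexity is needed.

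\begin{theorem}\label{conservation}
Let $\alpha>1/3$ and $u\in C^{1,\alpha}(\Sigma;\R^3)$ be an immersion. The limit $\cH(u)=\lim_{k\to\infty}\cH(v_k)$ exists and is the same for all sequences of smooth immersions $v_k$ that are bounded in $C^{1,\alpha}$ and converge to $u$ in $C^1$. Moreover, $\cH$ is constant along every bending that is H\"older continuous in $C^{1,\alpha}(\Sigma;\R^3)$ with an exponent greater than $1/3$.
\end{theorem}

Unlike the kinetic energy, $\cH$ is not coercive. It does detect ovaloids among nearby isometric maps, however. We always orient an ovaloid by its outward normal.

\begin{theorem}\label{reverse}
Let $u_0$ be an ovaloid and $\alpha>1/3$. There are $\delta,\,c>0$ with the following property. For every isometric map $u$ with $|u-u_0|_{C^{1,\alpha}}<\delta$, there is a rigid motion $\Phi$ such that
\[
\cH(u)\leq \cH(u_0)-c\,|\Phi\circ u-u_0|^2_{W^{1,2}}.
\]
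\end{theorem}

\begin{remark}
If $u_0$ is the unit sphere, Theorem \ref{reverse} is a reverse Minkowski inequality. It says that $\cH(u)\leq\sqrt{16\,\pi\,|\Sigma|}$ for all such $u$, with equality only if $u$ is round.
\end{remark}

The idea behind these results is taken from the work of O.~Chodosh, M.~Eichmair, and T.~Koerber \cite{CEK}, which builds on an example of F.~Glaudo \cite{Glaudo}. For the normal graph of a function $w$ over the unit sphere, the Taylor expansion of the Minkowski deficit $\cH-\sqrt{16\,\pi\,|\Sigma|}$ contains the terms
\begin{align}\label{taylor}
\frac12\int|\nabla w|^2-\frac12\int|\nabla w|^2\,\Delta w.
\end{align}
It is shown in \cite{CEK} that, at high frequencies, the cubic term can outweigh the quadratic one, however small $w$ is in $W^{2,p}$ with $p<\infty$.

We use this cubic term in two ways, which we first describe heuristically. It has four derivatives on three factors, so an oscillation with wavelength $\eps$ and slope $\eps^\alpha$ contributes at most $\eps^{3\alpha-1}$ to it. This is the source of the exponent $1/3$; see Lemma \ref{holomorphic} and Lemma \ref{cubic}. Next, for a surface that is isometric to the unit sphere, the Gauss equation \emph{forces} the cubic term to outweigh the quadratic one. Indeed, the leading terms of this equation are $\det\nabla^2w=\Delta w$, so that
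\[
-\frac12\int|\nabla w|^2\,\Delta w\approx\frac23\int w\,\det\nabla^2w\approx-\frac23\int|\nabla w|^2
\]
and \eqref{taylor} is approximately $-\frac16\int|\nabla w|^2$. To turn this into a proof, we subtract from $\cH$ an integral of the Gauss curvature that has the same cubic term. The difference admits a quadratic approximation in $C^{1,\alpha}$; see Lemma \ref{expansion}. The subtracted integral is intrinsic when $\alpha>1/3$; see Lemma \ref{egregium}. The commutator estimate that we need is a variant of those in \cite{CET,CDS}.

Theorem \ref{flexible} is proven by convex integration. We use the corrugations and the integration by parts device of \cite{CHI}; see also \cite{LewickaPakzad}. Since Theorem \ref{CHI theorem} gives no control on the dependence on a parameter, we carry out the construction in full. Instead of grouping the corrugations into stages, we decrease the amplitude at every step. Two integrations by parts per step then suffice.

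\section{Total mean curvature of $C^{1,\alpha}$ immersions}\label{section H}
Given maps $u,\,v:\Sigma\to\R^3$, we write $du\cdot dv$ for the symmetric tensor $\frac12\,(\partial_iu\cdot\partial_jv+\partial_ju\cdot\partial_iv)$. Let $v$ be a smooth immersion with oriented unit normal $\nu(v)$. Its fundamental forms are $g(v)=dv\cdot dv$ and $h(v)=dv\cdot d\nu(v)$. Let $H(v)$ be the trace and $K(v)$ the determinant of $h(v)$ with respect to $g(v)$ and let $dA(v)$ be the area element. Let $T(v)$ be the tensor $H(v)\,g(v)-h(v)$ with both indices raised. We write $\langle T,k\rangle=T^{ij}\,k_{ij}$. The tensor $T(v)$ is divergence free by the Codazzi equation, and $\langle T(v),h(v)\rangle=2\,K(v)$.

It suffices to prove Theorems \ref{rigid}, \ref{conservation}, and \ref{reverse} for $\alpha\in(1/3,1/2]$. We assume this in Sections \ref{section H}--\ref{section rigid}. The smoothing operators $S_\eps$ are defined in Appendix \ref{smoothing appendix}.

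\begin{lemma}\label{holomorphic}
Let $u_*\in C^{1,\alpha}(\Sigma;\R^3)$ be an immersion. There are $r,\,\eps_0,\,c>0$ with the following property. Let $m,\,y\in C^{1,\alpha}(\Sigma;\R^3)$ with $|m-u_*|_{C^{1,\alpha}}<r$ and $\eps\in(0,\eps_0]$. The function $\phi_\eps(z)=\cH(S_\eps(m+z\,y))$ extends holomorphically to $\{z\in\mathbb{C}:|z|\,|y|_{C^{1,\alpha}}<r\}$, where it satisfies
\[
|\partial_\eps\phi_\eps|\leq c\,\eps^{3\alpha-2}\qquad\text{and}\qquad|\phi_\eps|\leq c.
\]
\end{lemma}
\begin{proof}
In oriented coordinates, with $N=\partial_1v\times\partial_2v$,
\[
H\,dA=-g(v)^{ij}\,(\partial_i\partial_jv\cdot N)\,dx\qquad\text{and}\qquad K\,\nu\,dA=(\det g(v))^{-2}\,\det(\partial_i\partial_jv\cdot N)\,N\,dx.
\]
We extend the dot and cross products complex bilinearly. These expressions then make sense for smooth $v:\Sigma\to\mathbb{C}^3$ with $\det g(v)\neq0$. If $r$ and $\eps_0$ are small, $v=S_\eps(m+z\,y)$ is so close to $u_*$ in $C^1$ that $|\det g(v)|/\det g$ is bounded away from zero. Thus, $\phi_\eps$ is holomorphic and $\phi_{\eps_0}$ is bounded. By \eqref{var H},
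\[
\partial_\eps\phi_\eps(z)=2\int_\Sigma K(v)\,\nu(v)\cdot\partial_\eps v\,dA(v)
\]
for real $z$, and hence for all $z$ by analytic continuation. By \eqref{holder smoothing}, $|v|_{C^2}=O(1)\,\eps^{\alpha-1}$ and $|\partial_\eps v|_{C^0}=O(1)\,\eps^\alpha$. This gives the first estimate. Since $3\,\alpha-2>-1$, integration in $\eps$ gives the second.
\end{proof}

Taking $z=0$, we see that $\cH(S_\eps u)$ converges as $\eps\to0$, uniformly for $u$ near $u_*$. We denote the limit by $\cH(u)$. This is a continuous function on the set of immersions in $C^{1,\alpha}(\Sigma;\R^3)$. It agrees with the total mean curvature if $u$ is smooth, and it is invariant under rigid motions because these commute with $S_\eps$.

\begin{lemma}\label{cubic}
Let $u_*$, $r$, and $c$ be as in Lemma \ref{holomorphic}. If $u$ and $u'$ are isometric maps whose distance from $u_*$ in $C^{1,\alpha}$ is less than $r/2$, then
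\[
|\cH(u')-\cH(u)|\leq c\,r^{-3}\,|u'-u|^3_{C^{1,\alpha}}.
\]
\end{lemma}
\begin{proof}
We apply Lemma \ref{holomorphic} with $m=(u+u')/2$ and $y=u'-u$. By the Cauchy estimates, the $k$-th Taylor coefficient of $\phi_\eps$ at $0$ is bounded by $c\,r^{-k}\,|y|^k_{C^{1,\alpha}}$. Since $|y|_{C^{1,\alpha}}<r$ and the even terms cancel,
\[
|\phi_\eps(1/2)-\phi_\eps(-1/2)-\phi_\eps'(0)|\leq c\,r^{-3}\,|y|^3_{C^{1,\alpha}}.
\]
Note that $2\,dS_\eps m\cdot dS_\eps y=g(S_\eps u')-g(S_\eps u)$. By \eqref{var H}, \eqref{holder smoothing}, and Lemma \ref{commutator},
\[
\phi'_\eps(0)=\frac12\int_\Sigma\langle T(S_\eps m),g(S_\eps u')-g(S_\eps u)\rangle\,dA(S_\eps m)=O(1)\,\eps^{\alpha-1}\,\eps^{2\alpha}.
\]
Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conservation}]
A sequence as in the statement converges to $u$ in $C^{1,\beta}$ for every $\beta\in(1/3,\alpha)$. The first claim follows from the continuity of $\cH$ in $C^{1,\beta}$. Let $\{u_t\}$ be a bending that is H\"older continuous with exponent $\theta>1/3$. For every $t$, Lemma \ref{cubic} with $u_*=u_t$ gives $\cH(u_s)-\cH(u_t)=O(1)\,|s-t|^{3\theta}$ as $s\to t$. Hence $t\mapsto\cH(u_t)$ has derivative zero everywhere.
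\end{proof}

\section{Perturbations of ovaloids}
Let $u_0$ be an ovaloid. We write $\nu_0$, $h_0$, $K_0$, and $T_0$ for the quantities associated with $u_0$. Both $h_0$ and $T_0$ are positive definite. Norms, covariant derivatives, and integrals without an area element are taken with respect to $g$.

Let $\rho$ be the signed distance function of $u_0(\Sigma)$, positive on the outside. It is smooth near $u_0(\Sigma)$. For a smooth immersion $v$ that is close to $u_0$ in $C^0$, let
\[
\cN(v)=\int_\Sigma\rho(v)\,K(v)\,dA(v)\qquad\text{and}\qquad\cG(v)=\cH(v)-\frac23\,\cN(v).
\]
Given $y\in C^{1,\alpha}(\Sigma;\R^3)$, let
\[
\cE(y)=|y|_{L^2}^{1/2}\,|y|_{W^{1,2}}^{3/2}+|y|_{C^{1,\alpha}}\,|y|^2_{W^{1,2}}.
\]
The constants implied by $O(1)$ in this section and the next depend only on $u_0$ and $\alpha$.

\begin{lemma}\label{expansion}
Let $|y|_{C^{1,\alpha}}$ be sufficiently small and $w=y\cdot\nu_0$. Then
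\[
\limsup_{\eps\to0}\bigg|\cG(u_0+S_\eps y)-\cH(u_0)-\frac43\int_\Sigma K_0\,w-\frac13\int_\Sigma T_0(dw,dw)\bigg|=O(1)\,\cE(y).
\]
\end{lemma}
\begin{proof}
Let $y_\eps=S_\eps y$ if $\eps\in(0,1]$ and $y_\eps=(2-\eps)\,S_1y$ if $\eps\in[1,2]$. The estimates \eqref{holder smoothing} and \eqref{sobolev smoothing} hold for $y_\eps$ in place of $S_\eps y$ for all $\eps\in(0,2]\setminus\{1\}$. We abbreviate
\[
v=u_0+y_\eps,\qquad w_\eps=y_\eps\cdot\nu_0,\qquad J=|y_\eps|+|\nabla y_\eps|,\qquad L=1+|\nabla^2y_\eps|
\]
and indicate derivatives with respect to $\eps$ by a dot. By \eqref{var H} and \eqref{var N},
\begin{align}\label{var G}
\frac{d}{d\eps}\cG(v)=\int_\Sigma\dot y_\eps\cdot\nu(v)\,\Big[2\,K(v)\,\big(1-\nu(v)\cdot D\rho(v)\big)+\frac23\,\langle T(v),D^2\rho(dv,dv)\rangle\Big]\,dA(v).
\end{align}
Since $J$ is uniformly small, we have the pointwise estimates
\begin{gather*}
g(v)=g+O(J),\qquad\nu(v)=\nu_0+O(J),\qquad D\rho(v)=\nu_0+O(J),\qquad D^2\rho(dv,dv)=h_0+O(J),\\
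h(v)=-\nu(v)\cdot\nabla^2v=h_0-\nabla^2w_\eps+O(J\,L),\qquad K(v)=O(L^2).
\end{gather*}
As $\nu(v)$ and $D\rho(v)$ are unit vectors,
\[
1-\nu(v)\cdot D\rho(v)=\tfrac12\,|\nu(v)-D\rho(v)|^2=O(J^2).
\]
The expression $\langle T(v),k\rangle=\tr_{g(v)}h(v)\,\tr_{g(v)}k-\langle h(v),k\rangle_{g(v)}$ is symmetric in $h(v)$ and $k$. Therefore,
\[
\langle T(v),D^2\rho(dv,dv)\rangle=\langle T_0,h(v)\rangle+O(J\,L)=2\,K_0-\langle T_0,\nabla^2w_\eps\rangle+O(J\,L).
\]
We insert these estimates into \eqref{var G} and integrate by parts to obtain
\[
\frac{d}{d\eps}\bigg(\cG(v)-\frac43\int_\Sigma K_0\,w_\eps-\frac13\int_\Sigma T_0(dw_\eps,dw_\eps)\bigg)=O(1)\int_\Sigma|\dot y_\eps|\,\big(J+J\,|\nabla^2y_\eps|+J^2\,L^2\big).
\]
By \eqref{holder smoothing} and \eqref{sobolev smoothing},
\begin{align*}
\int_\Sigma|\dot y_\eps|\,J&\leq|\dot y_\eps|_{L^2}\,|J|_{L^2}=O(1)\,\eps^{-1/2}\,|y|_{L^2}^{1/2}\,|y|_{W^{1,2}}^{3/2},\\
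\int_\Sigma|\dot y_\eps|\,J\,|\nabla^2y_\eps|&\leq|\dot y_\eps|_{C^0}\,|J|_{L^2}\,|\nabla^2y_\eps|_{L^2}=O(1)\,\eps^{\alpha-1}\,|y|_{C^{1,\alpha}}\,|y|^2_{W^{1,2}},\\
\int_\Sigma|\dot y_\eps|\,J^2\,L^2&\leq|\dot y_\eps|_{C^0}\,|L|^2_{C^0}\,|J|^2_{L^2}=O(1)\,\eps^{3\alpha-2}\,|y|_{C^{1,\alpha}}\,|y|^2_{W^{1,2}}.
\end{align*}
All three powers of $\eps$ are integrable on $(0,2)$. To conclude, note that $y_2=0$, that $\cG(u_0)=\cH(u_0)$, and that $w_\eps\to w$ in $C^1$ as $\eps\to0$.
\end{proof}

\begin{lemma}\label{egregium}
Let $|y|_{C^{1,\alpha}}$ be sufficiently small and suppose that $u=u_0+y$ is isometric. Then
\[
\lim_{\eps\to0}\cN(u_0+S_\eps y)=\int_\Sigma\rho(u)\,K_0.
\]
\end{lemma}
\begin{proof}
Let $v=u_0+S_\eps y$, $\psi=\rho\circ v$, and $k=g(v)-g$. Since $u_0$ is smooth, $|v-S_\eps u|_{C^1}=O(\eps)$. By Lemma \ref{commutator} and \eqref{holder smoothing},
\[
|k|_{C^0}=O(\eps^{2\alpha}),\qquad|k|_{C^1}=O(\eps^{\alpha-1}),\qquad|\psi|_{C^1}=O(1),\qquad|\psi|_{C^2}=O(\eps^{\alpha-1}).
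\]
Consequently, the Hessian of $\psi$ with respect to $g_s=g+s\,k$ is $O(\eps^{\alpha-1})$, uniformly for $s\in[0,1]$. By \eqref{var K},
\[
\frac{d}{ds}\int_\Sigma\psi\,K_{g_s}\,dA_{g_s}=\frac12\int_\Sigma\langle k,\nabla^2_{g_s}\psi-(\Delta_{g_s}\psi)\,g_s\rangle_{g_s}\,dA_{g_s}=O(\eps^{3\alpha-1}).
\]
By the Gauss equation for the smooth immersions $u_0$ and $v$, we have $K_{g_0}=K_0$ and $K_{g_1}=K(v)$. Thus, $\cN(v)=\int_\Sigma\psi\,K_0+O(\eps^{3\alpha-1})$. Finally, $\psi\to\rho(u)$ uniformly.
\end{proof}

\begin{lemma}\label{korn}
Let $\eta>0$. There is $\delta>0$ with the following property. If $u_0+y$ is isometric, $|y|_{C^1}<\delta$, and
\begin{align}\label{orthogonal}
\int_\Sigma y\cdot(a+b\times u_0)=0\qquad\text{for all }a,\,b\in\R^3,
\end{align}
then $|y|_{L^2}\leq\eta\,|y|_{W^{1,2}}$.
\end{lemma}
\begin{proof}
If not, there are such maps $y_k\to0$ in $C^1$ with $|y_k|_{L^2}>\eta\,|y_k|_{W^{1,2}}$. A subsequence of $z_k=y_k/|y_k|_{W^{1,2}}$ converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $z\neq0$ that satisfies \eqref{orthogonal}. Since $2\,du_0\cdot dz_k=-dy_k\cdot dz_k\to0$ in $L^2$, we have $du_0\cdot dz=0$. By Lemma \ref{infinitesimal}, $z=a+b\times u_0$ for some $a,\,b\in\R^3$. This contradicts \eqref{orthogonal}.
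\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{section rigid}
\begin{proof}[Proof of Theorem \ref{reverse}]
Let $\Phi$ be a rigid motion that minimizes $|\Phi\circ u-u_0|_{L^2}$. Then $|\Phi\circ u_0-u_0|_{L^2}\leq2\,|u-u_0|_{L^2}$. As $u_0(\Sigma)$ does not lie in a plane, the affine map $\Phi$ differs from the identity by $O(\delta)$. Replacing $u$ by $\Phi\circ u$, we may assume that $\Phi$ is the identity and that $y=u-u_0$ satisfies $|y|_{C^{1,\alpha}}=O(\delta)$. By minimality, $y$ is orthogonal in $L^2$ to $a+b\times u$ for all $a,\,b\in\R^3$. Since $y\cdot(b\times y)=0$, this is \eqref{orthogonal}.

Let $w=y\cdot\nu_0$ and note that $\rho(u)=w+O(|y|^2)$. By Theorem \ref{conservation}, $\cH(u_0+S_\eps y)\to\cH(u)$ as $\eps\to0$. Lemma \ref{expansion} and Lemma \ref{egregium} give
\begin{align}\label{second order}
\cH(u)-\cH(u_0)=2\int_\Sigma K_0\,w+\frac13\int_\Sigma T_0(dw,dw)+O(1)\,\cE(y).
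\end{align}
Let $Q=\int_\Sigma\langle T_0,dy\cdot dy\rangle$. As in the integral formula of \cite{Herglotz}, we pair the equation $2\,du_0\cdot dy+dy\cdot dy=0$ with $T_0$. Since $T_0$ is divergence free and $\nabla^2u_0=-h_0\,\nu_0$, we find that
\[
4\int_\Sigma K_0\,w=-Q.
\]
Moreover, since $dw=\nu_0\cdot dy+O(|y|)$ and $T_0$ is positive definite,
\[
\int_\Sigma T_0(dw,dw)\leq Q+O(1)\,|y|_{L^2}\,|y|_{W^{1,2}}.
\]
In view of \eqref{second order},
\[
\cH(u)-\cH(u_0)\leq-\frac16\,Q+O(1)\,\cE(y).
\]
There is $c_0>0$ such that $Q\geq c_0\,(|y|^2_{W^{1,2}}-|y|^2_{L^2})$. By Lemma \ref{korn}, both $|y|^2_{L^2}$ and $\cE(y)$ are bounded by an arbitrarily small multiple of $|y|^2_{W^{1,2}}$ once $\delta$ is small enough. This proves the theorem with $c=c_0/12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $I$ be the set of $t\in[0,1]$ such that $u_t$ is the composition of $u_0$ with a rigid motion. It is closed and contains $0$. Let $t_0\in I$ and $u_{t_0}=\Phi\circ u_0$. If $t$ is close to $t_0$, then $\Phi^{-1}\circ u_t$ is close to $u_0$ in $C^{1,\alpha}$. By Theorem \ref{conservation}, $\cH(\Phi^{-1}\circ u_t)=\cH(u_0)$. By Theorem \ref{reverse}, $t\in I$. Hence $I$ is open in $[0,1]$ and $I=[0,1]$.
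\end{proof}

\section{Proof of Theorem \ref{flexible}}
Let $\alpha\in(0,1/3)$. We choose $\beta\in(\alpha,1/3)$, then $b>1$, and then $\gamma>0$ such that
\[
\beta\,b\,(1+b+b^2)<1,\qquad2\,b^3<3,\qquad\text{and}\qquad\beta\,b\,(2\,b-1)-(b-1)<\gamma<\beta.
\]
The last condition can be met because $\beta\,(2\,b+1)<1$. Given a large number $\Lambda$ and $j\geq0$, let
\[
\lambda_j=\Lambda^{b^j},\qquad\delta_j=\lambda_j^{-\beta},\qquad\text{and}\qquad\omega_j=\lambda_j^{1-\gamma}.
\]
Comparing exponents, we find $\sigma>0$ such that, for all $j\geq1$,
\begin{align}\label{parameters}
\max\bigg\{\frac{\delta_j\,\omega_{j-1}}{\lambda_j\,\delta_{j+1}^2},\ \frac{\delta_j^2\,\lambda_{j-1}^2}{\lambda_j^2\,\delta_{j+3}^2},\ \frac{\delta_j^3}{\delta_{j+3}^2},\ \frac{\delta_j\,\lambda_j}{\omega_j},\ \frac{\omega_{j-1}}{\omega_j}\bigg\}\leq\lambda_{j-1}^{-\sigma}.
\end{align}
In particular, $\omega_{j-1}\leq\delta_j\,\lambda_j$. We take $\Lambda$ so large that $2^j\leq\lambda_{j-1}$ for all $j\geq1$. All constants in this section are independent of $j$ and $\Lambda$.

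We identify an open subset of $\Sigma$ with the disc $B_4\subset\R^2$ and use $\nabla$ for coordinate derivatives in $x\in B_4$. Let $r>0$ be such that all matrices at distance at most $2\,r$ from $\{du_0(x):x\in\bar B_3\}$ have rank two. Let $\xi_1,\,\xi_2,\,\xi_3$ be the covectors $dx^1$, $dx^2$, $dx^1+dx^2$ and let $\xi_{j+3}=\xi_j$. We write $\xi^2=\xi\otimes\xi$ and $\xi\odot Y=\sym(\xi\otimes Y)$. Any three consecutive $\xi_j^2$ form a basis of the symmetric matrices.

Let $\zeta:\R\to[0,1]$ be smooth with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. We define
\[
\chi_j(x,t)=\zeta(2^j\,t)\,\zeta(2^j\,(4-|x|^2)).
\]
Note that $\spt\chi_j\subset B_2\times(0,1]$, that $\chi_{j+1}=1$ on $\spt\chi_j$, and that $\nabla^k\partial_t^l\chi_j=O(1)\,2^{j(k+l)}$ for fixed $k$ and $l$. Let
\[
\|f\|_j=\sum_{k=0}^2\sum_{l=0}^1\lambda_j^{-k}\,2^{-jl}\sup_{B_3\times[0,1]}|\nabla^k\partial_t^lf|.
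\]
These norms decrease with $j$ and satisfy $\|f_1\,f_2\|_j=O(1)\,\|f_1\|_j\,\|f_2\|_j$.

We call a smooth map $v_j:\Sigma\times[0,1]\to\R^3$ \emph{admissible at level $j$} if
\begin{gather}
g(v_j)=g-\sum_{i>j}\delta_i^2\,\chi_i^2\,\xi_i^2-\sum_{i=j+1}^{j+3}e_{j,i}\,\xi_i^2\qquad\text{with}\qquad\|e_{j,i}\|_j\leq\frac{j+4-i}{4}\,\delta_i^2,\label{defect}\\
\|\nabla^2v_j\|_j\leq\omega_j,\qquad\text{and}\qquad\sup_{B_3\times[0,1]}\big(|dv_j-du_0|+2^{-j}\,|\partial_tdv_j|\big)\leq(1-2^{-j-1})\,r,\label{bounds}
\end{gather}
where the $e_{j,i}$ are smooth functions supported in $\spt\chi_j$.

\begin{lemma}\label{start}
If $\Lambda$ is sufficiently large, there is a map $v_0$ that is admissible at level $0$ and satisfies $v_0(\,\cdot\,,0)=u_0$. Moreover, $v_0(\,\cdot\,,t)\to u_0$ in $C^1$ as $\Lambda\to\infty$, uniformly in $t$.
\end{lemma}
\begin{proof}
The tensor $D=\sum_{i\geq1}\delta_i^2\,\chi_i^2\,\xi_i^2$ is smooth on $\Sigma\times[0,1]$ and vanishes at $t=0$. It tends to zero with all derivatives as $\Lambda\to\infty$. Let $v_0(\,\cdot\,,t)=U(g-D(\,\cdot\,,t))$ where $U$ is the map from Lemma \ref{weyl}. Then \eqref{defect} holds with $e_{0,i}=0$. As $\Lambda\to\infty$, we have $v_0\to u_0$ and $\partial_tv_0\to0$ with all derivatives in $x$, uniformly in $t$, while $\omega_0\to\infty$. This gives \eqref{bounds}.
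\end{proof}

\begin{lemma}\label{step}
If $\Lambda$ is sufficiently large, the following holds for all $j\geq1$. Let $v_{j-1}$ be admissible at level $j-1$. There is a smooth map $p_j$ supported in $\spt\chi_j$ such that $v_j=v_{j-1}+p_j$ is admissible at level $j$ and
\begin{align}\label{increment}
\nabla^k\partial_t^lp_j=O(1)\,2^{jl}\,\delta_j\,\lambda_j^{k-1}\qquad\text{for }k\leq4\text{ and }l\leq1.
\end{align}
Moreover, if $\chi_j(0,t)=1$ and $x_j=\pi\,\xi_j/(2\,\lambda_j\,|\xi_j|^2)\in\R^2$, then
\begin{align}\label{oscillation}
|dp_j(0,t)-dp_j(x_j,t)|\geq\delta_j/4.
\end{align}
\end{lemma}
\begin{proof}
We abbreviate $v=v_{j-1}$, $e=e_{j-1,j}$, $\mu=\lambda_{j-1}$, $\lambda=\lambda_j$, $\delta=\delta_j$, $\omega=\omega_{j-1}$, and $\xi=\xi_j$. Recall that $\omega\leq\mu$ and $\omega\leq\delta\,\lambda$. All estimates below are on $B_2\times[0,1]$.

We say that a smooth function $f$ is \emph{slow of size $M$}, respectively \emph{fast of size $M$}, if
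\[
|\nabla^k\partial_t^lf|\leq c_k\,M\,2^{jl}\,\mu^{\min\{k,2\}}\,\lambda^{\max\{k-2,0\}},\qquad\text{respectively}\qquad|\nabla^k\partial_t^lf|\leq c_k\,M\,2^{jl}\,\lambda^k,
\]
for all $k\geq0$ and $l\leq1$. Both classes are closed under products, and the sizes multiply. Composition with a fixed smooth function on a compact set preserves being slow of size $1$. If $f$ is slow of size $M$ and $m\leq2$, then $\nabla^mf$ is fast of size $M\,\mu^m$. Only finitely many of the constants $c_k$ will matter.

Fix $\varphi\in C^\infty_c(B_1)$ with integral $1$ whose moments of orders one and two vanish. A tilde denotes convolution in $x$ with $\lambda^2\,\varphi(\lambda\,x)$. Note that $\tilde f$ is slow of size $\|f\|_{j-1}$. Let
\[
s=\sqrt{1+\delta^{-2}\,e}\qquad\text{and}\qquad a=\delta\,\chi_j\,\tilde s.
\]
By \eqref{defect}, $s\geq1/2$ and $\|s\|_{j-1}=O(1)$. Since $2^j\leq\mu$, the function $a$ is slow of size $\delta$. By Taylor's theorem and \eqref{bounds},
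\begin{align}\label{mollification}
\|s-\tilde s\|_j=O(1)\,\mu^2\,\lambda^{-2}\qquad\text{and}\qquad\|dv-d\tilde v\|_j=O(1)\,\omega\,\mu^2\,\lambda^{-3}=O(1)\,\delta\,\mu^2\,\lambda^{-2},
\end{align}
with the suprema taken over $B_2\times[0,1]$. In particular, $|d\tilde v-du_0|\leq2\,r$ if $\Lambda$ is large. Moreover, $\nabla^2\tilde v$ is slow of size $\omega$ and $d\tilde v$ is slow of size $1$. Let $\nu=\nu(\tilde v)$ and $h=h(\tilde v)$. Let $\tau^1,\,\tau^2$ be the vectors tangent to $\tilde v$ with $\tau^k\cdot\partial_l\tilde v$ equal to $1$ if $k=l$ and to $0$ otherwise. Then $\nu$ and $\tau^k$ are slow of size $1$, while $\nabla\nu$, $\nabla\tau^k$, and $h$ are slow of size $\omega$.

Since $\xi$ and $\xi_{j+1}$ are linearly independent, every symmetric matrix $B$ can be written as
\[
B=\xi\odot Y(B)+F(B)\,\xi_{j+1}^2
\]
with linear maps $Y$ and $F$. Let $B_0=a\,h$ and $B_{m+1}=\sym\nabla(Y(B_m))$. For $m\leq2$, $B_m$ is fast of size $\delta\,\omega\,\mu^m$. With $\vartheta=\lambda\,\xi(x)$, we define $p_j=f\,\nu+X_k\,\tau^k$ where
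\begin{align*}
f&=\frac{\sqrt2\,\sin\vartheta}{\lambda}\,a,\\
X&=-\frac{\sin2\vartheta}{4\,\lambda}\,a^2\,\xi+\frac{\cos2\vartheta}{4\,\lambda^2}\,a\,da+\frac{\sqrt2\,\cos\vartheta}{\lambda^2}\,Y(B_0)-\frac{\sqrt2\,\sin\vartheta}{\lambda^3}\,Y(B_1).
\end{align*}
Then $f$ is fast of size $\delta/\lambda$ and $X$ is fast of size $\delta^2/\lambda$. This proves \eqref{increment}. Together with \eqref{parameters}, it also proves \eqref{bounds} at level $j$ when $\Lambda$ is large.

We turn to \eqref{defect}. Note that
\[
df\otimes df=(1+\cos2\vartheta)\,a^2\,\xi^2+\frac{2\,\sin2\vartheta}{\lambda}\,a\,\xi\odot da+\frac{2\,\sin^2\vartheta}{\lambda^2}\,da\otimes da.
\]
The first two terms of $X$ contribute
\[
-\cos2\vartheta\,a^2\,\xi^2-\frac{2\,\sin2\vartheta}{\lambda}\,a\,\xi\odot da+\frac{\cos2\vartheta}{2\,\lambda^2}\,\sym\nabla(a\,da)
\]
to $2\,\sym\nabla X$. The last two terms contribute
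\[
-\frac{2\,\sqrt2\,\sin\vartheta}{\lambda}\,\xi\odot Y(B_0)+\frac{2\,\sqrt2\,\cos\vartheta}{\lambda^2}\,\big(B_1-\xi\odot Y(B_1)\big)-\frac{2\,\sqrt2\,\sin\vartheta}{\lambda^3}\,B_2.
\]
It follows that
\begin{align}\label{main identity}
2\,f\,h+2\,\sym\nabla X+df\otimes df=a^2\,\xi^2+\Psi\,\xi_{j+1}^2+R_1
\end{align}
where
\begin{align*}
\Psi&=\frac{2\,\sqrt2\,\sin\vartheta}{\lambda}\,F(B_0)+\frac{2\,\sqrt2\,\cos\vartheta}{\lambda^2}\,F(B_1),\\
R_1&=\frac{2\,\sin^2\vartheta}{\lambda^2}\,da\otimes da+\frac{\cos2\vartheta}{2\,\lambda^2}\,\sym\nabla(a\,da)-\frac{2\,\sqrt2\,\sin\vartheta}{\lambda^3}\,B_2.
\end{align*}
Here, $\Psi$ is fast of size $\delta\,\omega/\lambda$ and $R_1$ is fast of size $\delta^2\,\mu^2/\lambda^2$. Next,
\begin{align*}
g(v+p_j)-g(v)&=2\,d\tilde v\cdot dp_j+dp_j\cdot dp_j+2\,(dv-d\tilde v)\cdot dp_j,\\
2\,d\tilde v\cdot dp_j&=2\,f\,h+2\,\sym\nabla X+2\,X_k\,d\tilde v\cdot d\tau^k.
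\end{align*}
The term $X_k\,d\tilde v\cdot d\tau^k$ is fast of size $\delta^3$. Since $dp_j-\nu\,df$ is fast of size $\delta^2$, the difference $dp_j\cdot dp_j-df\otimes df$ is also fast of size $\delta^3$. Moreover, since $\chi_j=1$ on $\spt e$,
\[
a^2=\delta^2\,\chi_j^2+e+\delta^2\,\chi_j^2\,(\tilde s^2-s^2).
\]
Combining these facts with \eqref{mollification} and \eqref{main identity}, we obtain
\[
g(v_j)=g(v)+(\delta^2\,\chi_j^2+e)\,\xi^2+\Psi\,\xi_{j+1}^2+R
\]
where $\Psi$ and $R$ are supported in $\spt\chi_j$ and
\[
\|\Psi\|_j=O(1)\,\delta\,\omega\,\lambda^{-1},\qquad\|R\|_j=O(1)\,(\delta^2\,\mu^2\,\lambda^{-2}+\delta^3).
\]
We write $\Psi\,\xi_{j+1}^2+R=\sum_{i=j+1}^{j+3}q_i\,\xi_i^2$. By \eqref{parameters}, $\|q_i\|_j=O(1)\,\Lambda^{-\sigma}\,\delta_i^2$, which is at most $\delta_i^2/4$ if $\Lambda$ is large. Thus, \eqref{defect} holds at level $j$ with $e_{j,i}=e_{j-1,i}-q_i$, where $e_{j-1,j+3}=0$.

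Finally,
\[
dp_j=\sqrt2\,a\,\cos\vartheta\,\nu\,\xi+O(1)\,\delta\,(\mu\,\lambda^{-1}+\delta).
\]
We have $\cos\vartheta=1$ at $x=0$ and $\cos\vartheta=0$ at $x=x_j$. If $\chi_j(0,t)=1$ and $\Lambda$ is large, then $a(0,t)\geq\delta/4$ by \eqref{mollification}. As $|\xi|\geq1$, this implies \eqref{oscillation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flexible}]
Starting from Lemma \ref{start}, we apply Lemma \ref{step} inductively. By \eqref{increment} and interpolation,
\[
\sup_{t\in[0,1]}\big(|p_j(\,\cdot\,,t)|_{C^{1,\alpha}}+|\partial_tp_j(\,\cdot\,,t)|_{C^{1,\alpha}}\big)=O(1)\,2^j\,\lambda_j^{\alpha-\beta}.
\]
The right-hand side is summable. Hence $v_j$ converges in $C^1([0,1];C^{1,\alpha}(\Sigma;\R^3))$ to a curve $t\mapsto u_t$. This curve starts at $u_0$ because each $p_j$ vanishes at $t=0$. By \eqref{defect}, each $u_t$ is isometric. If $\Lambda$ is large, $u_t$ is close to $u_0$ in $C^1$ and hence an embedding.

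Let $t>0$. Then $\chi_j(0,t)=1$ for all large $j$, so that \eqref{oscillation} holds. By \eqref{bounds} and \eqref{parameters}, as $j\to\infty$,
\[
|dv_{j-1}(0,t)-dv_{j-1}(x_j,t)|=O(1)\,\omega_{j-1}\,\lambda_j^{-1}=o(\delta_j).
\]
By \eqref{increment}, $\sum_{i>j}\sup|dp_i|=o(\delta_j)$. It follows that $|du_t(0)-du_t(x_j)|\geq\lambda_j^{-\beta}/8$ for all large $j$. Since $|x_j|\leq2/\lambda_j$ and $\beta<1/3$, the map $u_t$ is not of class $C^{1,1/3}$.
\end{proof}

\appendix
\section{Variation formulae}
Let $\{g_s\}$ be a smooth family of metrics on $\Sigma$. The standard formula for the variation of the scalar curvature gives
\begin{align}\label{var K}
\partial_s(K_{g_s}\,dA_{g_s})=\frac12\,\big(\dv\dv\dot g_s-\Delta\tr\dot g_s\big)\,dA_{g_s},
\end{align}
where the operators are those of $g_s$.

\begin{lemma}
Let $v=v_s$ be a smooth family of immersions and $f=\dot v\cdot\nu$. Let $\rho$ be a smooth function defined near the image of $v$. Then
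\begin{align}
\frac{d}{ds}\cH(v)&=2\int_\Sigma K\,f\,dA=\frac12\int_\Sigma\langle T,\partial_sg(v)\rangle\,dA,\label{var H}\\
\frac{d}{ds}\int_\Sigma\rho(v)\,K\,dA&=\int_\Sigma f\,\big(3\,K\,\nu\cdot D\rho-\langle T,D^2\rho(dv,dv)\rangle\big)\,dA.\label{var N}
\end{align}
\end{lemma}
\begin{proof}
The tangential part of $\dot v$ contributes to none of these expressions. For the last term in \eqref{var H}, this is because $\dv T=0$. We may therefore assume that $\dot v=f\,\nu$. Then $\partial_sg(v)=2\,f\,h$, $\partial_sdA=f\,H\,dA$, and $\partial_sH=-\Delta f-|h|^2\,f$. Since $H^2-|h|^2=2\,K=\langle T,h\rangle$, we obtain \eqref{var H}. By \eqref{var K},
\[
\partial_s(K\,dA)=-\dv\dv(f\,T)\,dA.
\]
Integrating by parts and using that $\nabla^2(\rho\circ v)=D^2\rho(dv,dv)-(\nu\cdot D\rho)\,h$, we obtain \eqref{var N}.
\end{proof}

\section{Smoothing}\label{smoothing appendix}
Let $\{\eta_k\}$ be a finite partition of unity on $\Sigma$ subordinate to coordinate charts. We scale the charts so that each contains the $2$-neighborhood of $\spt\eta_k$. Let $\varphi\in C_c^\infty(B_1)$ be even with integral $1$ and $\varphi_\eps(x)=\eps^{-2}\,\varphi(x/\eps)$. For $\eps\in(0,1]$, let
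\[
S_\eps y=\sum_k\eta_k\,(y*_k\varphi_\eps)
\]
where $*_k$ is convolution in the $k$-th chart. The kernel $\partial_\eps\varphi_\eps$ has vanishing integral and vanishing first moments. The usual estimates for convolutions give
\begin{equation}\label{holder smoothing}
\begin{aligned}
|S_\eps y|_{C^{1,\alpha}}+\eps^{1-\alpha}\,|S_\eps y|_{C^2}&=O(1)\,|y|_{C^{1,\alpha}},\\
|S_\eps y-y|_{C^1}+|\partial_\eps S_\eps y|_{C^0}&=O(1)\,\eps^\alpha\,|y|_{C^{1,\alpha}}
\end{aligned}
\end{equation}
and
\begin{equation}\label{sobolev smoothing}
\begin{aligned}
|S_\eps y|_{W^{1,2}}+\eps\,|S_\eps y|_{W^{2,2}}&=O(1)\,|y|_{W^{1,2}},\\
|\partial_\eps S_\eps y|_{L^2}&=O(1)\,\min\{|y|_{W^{1,2}},\,\eps^{-1}\,|y|_{L^2}\}.
\end{aligned}
\end{equation}

\begin{lemma}[cp.~\cite{CDS}]\label{commutator}
Let $\alpha\in(0,1/2]$ and $u\in C^{1,\alpha}(\Sigma;\R^3)$ be isometric. Then
\[
|g(S_\eps u)-g|_{C^0}=O(1)\,\eps^{2\alpha}
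\]
where the constant depends on $u$ only through a bound on $|u|_{C^{1,\alpha}}$.
\end{lemma}
\begin{proof}
By \eqref{holder smoothing}, $g(S_\eps u)-g=2\,du\cdot(dS_\eps u-du)+O(\eps^{2\alpha})$. Since $\sum_kd\eta_k=0$,
\[
dS_\eps u-du=\sum_k\eta_k\,(du*_k\varphi_\eps-du)+O(\eps).
\]
If $|x'-x|\leq\eps$ in the $k$-th chart, then
\[
2\,du(x)\cdot(du(x')-du(x))=g(x')-g(x)-(du(x')-du(x))\cdot(du(x')-du(x))=O(\eps^{2\alpha}).
\]
It remains to integrate this against $\varphi_\eps(x-x')$ and to sum over $k$.
\end{proof}

\section{Ovaloids}
We collect two classical facts about an ovaloid $u_0$.

\begin{lemma}\label{infinitesimal}
Let $z\in W^{1,2}(\Sigma;\R^3)$ satisfy $du_0\cdot dz=0$. There are $a,\,b\in\R^3$ with $z=a+b\times u_0$.
\end{lemma}
\begin{proof}
For smooth $z$, this is the infinitesimal rigidity of ovaloids; see \cite[Chapter 12]{Spivak}. In general, we write $z=du_0(X)+w\,\nu_0$, so that $\mathcal{L}_Xg+2\,w\,h_0=0$. The component of $\mathcal{L}_Xg$ orthogonal to $h_0$ therefore vanishes. This is a first order system of two equations for the two components of $X$. It is elliptic, since the symmetric product of two non-zero covectors is non-zero and has non-positive determinant, and thus is not a multiple of $h_0$. Hence $X$ is smooth, and so is $w$.
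\end{proof}

The second fact is the openness part of the solution of the Weyl problem by L.~Nirenberg \cite{Nirenberg}. The smooth dependence on the metric is provided by R.~Hamilton's treatment with the Nash--Moser theorem.

\begin{lemma}[{\cite[Part III, Theorem 1.1.3 and \S2.1]{Hamilton}}]\label{weyl}
There are a neighborhood $\mathcal{U}$ of $g$ in the Fr\'echet space of smooth symmetric $2$-tensors on $\Sigma$ and a smooth map $U:\mathcal{U}\to C^\infty(\Sigma;\R^3)$ such that $U(g)=u_0$ and $dU(g')\cdot dU(g')=g'$ for all $g'\in\mathcal{U}$.
\end{lemma}

\end{document}
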